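\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\err}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Learning Mixtures of Gaussians Using the DDPM Objective,\\ Without a Warm Start}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gradient descent on the denoising diffusion probabilistic model (DDPM) objective is known to learn a mixture of $K$ identity-covariance Gaussians when $K=2$, or when the centers are well separated and a warm start is given. For general mixtures, the known guarantees for minimizing this objective require quasi-polynomial time.

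We remove both the separation and the warm start, and we show that this cannot be done with the usual student network.
\begin{enumerate}
\item Projected gradient steps on the DDPM objective, applied layer by layer to a deep student, learn the score of \emph{every} such mixture in polynomial time.
\item If the centers are $\Omega(\sqrt{\log K})$-separated, which is the optimal order, these steps followed by stochastic gradient descent on the usual student recover the centers in polynomial time.
\item Without separation, no polynomial-time algorithm can train the usual student, at any width, unless $\mathsf{NP}=\mathsf{RP}$. In particular, proper learning of spherical Gaussian mixtures is $\mathsf{NP}$-hard.
\end{enumerate}
The algorithm rests on two facts. The DDPM gradient for a new hidden layer has rank at most $K$, and the objective for a normalized quadratic output layer has no bad stationary points.
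\end{abstract}

\tableofcontents

\section{Introduction}

A diffusion model is built in two steps. One first fits a student network to the score of the data at a range of noise levels, by gradient descent on the DDPM objective~\cite{HJA20}. One then uses the fitted scores to simulate a reverse diffusion. The second step is well understood~\cite{CCL23,LLT23}. Much less is known about the first, even for the mixture
\begin{equation}\label{eq:mixture}
q=\frac1K\sum_{i=1}^K\N(\mu_i^*,\Id),\qquad \mu_i^*\in\R^d,\quad \|\mu_i^*\|\le B .
\end{equation}

Shah, Chen and Klivans~\cite{SCK23} gave the first guarantees for this model. Their student is itself the score of a mixture with trainable centers, and we call it the \emph{mixture student}. They showed that gradient descent learns two components from a random initialization. It also learns $K$ separated components if it is started close to the true centers. This leaves the following question:
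\begin{center}
\emph{Can gradient-based training on the DDPM objective learn $K$ Gaussians\\ from scratch in polynomial time?}
\end{center}
We show that it can if the student is made deeper, and that in general it cannot with the mixture student.

\begin{theorem}[Informal, see Theorems~\ref{thm:score} and~\ref{thm:weights}]\label{thm:inf1}
Layerwise projected gradient steps on the DDPM objective, from a data-independent initialization, learn the score of any mixture of $K$ identity-covariance Gaussians to error $\eps$ in time $\poly(d,K,B,1/\eps)$.
\end{theorem}

\begin{theorem}[Informal, see Theorem~\ref{thm:param}]\label{thm:inf2}
If the centers in~\eqref{eq:mixture} are $\Omega(\sqrt{\log K})$-separated, gradient-based training on the DDPM objective recovers them to error $\eps$ in time $\poly(d,K,B)/\eps^2$, with no warm start.
\end{theorem}

\begin{theorem}[Informal, see Theorem~\ref{thm:hard}]\label{thm:inf3}
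Unless $\mathsf{NP}=\mathsf{RP}$, no algorithm achieves the guarantee of Theorem~\ref{thm:inf1} with the mixture student, even if the student has trainable mixing weights and any number of components.
\end{theorem}

\begin{algorithm}[t]
\DontPrintSemicolon
\caption{\textsc{AnnealedDenoiser}$(t,\eps,\delta)$}\label{alg:main}
Set the list of anchors to $\mathcal S=\{0\}$, and let $j_*=\lceil\log_2B\rceil$\;
\For{$t'=t+j_*\ln2,\ t+(j_*-1)\ln2,\ \ldots,\ t$}{
For each $a\in\mathcal S$ and $\ell=1,\dots,M$, set the hidden layer $W^a_\ell$ by one projected gradient step on the DDPM objective $L_{t'}$ (Eq.~\eqref{eq:step})\label{line:trunk}\;
Draw random biases, run projected SGD on $L_{t'}$ over the output layer (Eq.~\eqref{eq:head}), and let $D$ be the denoiser at a uniformly random iterate\label{line:head}\;
Draw $x_1,\dots,x_J\sim q_{t'}$ and set $\mathcal S=\{2D(x_1),\dots,2D(x_J)\}$\label{line:anchors}\;
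}
\Return the score estimate $s(x)=D(x)-x$
\end{algorithm}

Algorithm~\ref{alg:main} summarizes the training procedure, and Section~\ref{sec:result} defines the student. Theorem~\ref{thm:inf2} removes the warm start from the $K$-component theorem of~\cite{SCK23}, together with the lower limit on $\eps$ imposed there. That theorem is stated for separation $\Omega(\sqrt{\log\min(K,d)})$, which agrees with ours when $d\ge K^{\Omega(1)}$. Without a warm start, separation $o(\sqrt{\log K})$ can force a superpolynomial sample size already for $d=O(\log K)$~\cite{RV17}.

Our training is layerwise rather than end-to-end, the architecture is designed for this problem, and the polynomials have large degree. We do not settle whether plain gradient descent on the mixture student alone can succeed from a random start at separation $\Theta(\sqrt{\log K})$.

\subsection{Related work}

\paragraph{Provable score estimation.}
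Gatmiry, Kelner and Lee~\cite{GKL24} learn the scores of Gaussian location mixtures in quasi-polynomial time by piecewise polynomial regression. We borrow their idea of using the denoiser at one noise level to locate the centers roughly at the next. Chen, Kontonis and Shah~\cite{CKS24} handle general covariances in time exponential in $\poly(K)$. Theorem~\ref{thm:inf1} is, to our knowledge, the first polynomial bound for training on the DDPM objective with general $K$ and no warm start.

\paragraph{Global convergence of gradient methods.}
For over-parameterized score matching, \cite{ZXZ25} treats a single Gaussian target, and~\cite{Tyu26} studies a different objective, the reverse Fisher divergence. Over-parameterized gradient EM converges from a random start when the separation is at least of order $\sqrt d$~\cite{ZXFD25}. A closely related iteration can fail at separation $d^{1/2-c}$~\cite{ZZX26}. At separation $\sqrt{\log K}$, the known guarantees for EM are local~\cite{KC20,SN21}.

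\paragraph{Learning mixtures of Gaussians.}
Liu and Li~\cite{LL22} introduced implicit moment estimation and used it to cluster in polynomial time at separation $(\log K)^{1/2+c}$. Diakonikolas and Kane~\cite{DK24} reached separation $\sqrt{\log(K/\eps)}$ when all pairwise distances are comparable. They also gave a polynomial-time density estimator for centers in a ball of radius $O(\sqrt{\log K})$. Our hidden layers carry out the recursive subspace compression of these two papers by means of DDPM gradients.

Recently Do and Dao~\cite{DD26} combined anchors, Gaussian sample splitting and low-rank moment estimates into a polynomial-time density estimator for arbitrary centers and weights. So the existence of \emph{some} efficient learner is known. What Theorems~\ref{thm:inf1} and~\ref{thm:inf2} add is that training on the DDPM objective is such a learner.

The estimators of~\cite{DK24,DD26} are improper: their output is not a Gaussian mixture. The proper learners of~\cite{SOAJ14,HC26} are polynomial only for fixed $K$. Theorem~\ref{thm:inf3} shows that a polynomial-time learner must be improper unless $\mathsf{NP}=\mathsf{RP}$. Earlier hardness results for density estimation~\cite{DKS17,BRST21} use non-spherical covariances, and we know of none for the identity-covariance case.

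\subsection{Technical overview}

\paragraph{Hidden layers: connection to subspace iteration.}
Suppose we know a point $a$, called an anchor, within $O(\sqrt{\log K})$ of a center $\mu_i$. We split the input into many weak views that are independent given the component. The square root of the likelihood ratio between $\N(\mu_i,\Id)$ and $\N(a,\Id)$ is then close to a product of affine functions of the views. A multiplicative network of width $O(K)$ can represent all these products at once.

To train a layer, we run the network on two disjoint sets of views and take one gradient step. By conditional independence, the gradient is a random sketch of a positive semidefinite matrix of rank at most $K$, and its row space is the subspace that the layer should keep. This extends the link between DDPM gradients and power iteration found in~\cite{SCK23}. Clipping the activations controls the components far from $a$ and does not increase the rank. Feature learning in one gradient step appears in~\cite{DLS22}, and the sketching argument is that of~\cite{HMT11}.

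\paragraph{Output layer: no bad stationary points.}
The features now approximately span the square roots of the component densities. The true denoiser is therefore close to a ratio of positive semidefinite quadratic forms in the features, a kind of model studied in~\cite{RC21}. The DDPM objective is not convex in these forms. However, moving toward the true forms moves the output toward the true denoiser at every input simultaneously. This gives an inequality in the spirit of weak quasi-convexity~\cite{HMR18}, which is enough for SGD to converge.

\paragraph{Annealing the noise.}
At high noise the origin is an anchor for every center. At any noise level, an accurate denoiser maps a typical sample to within $O(\sqrt{\log K})$ of its center. Denoised samples thus serve as anchors at the next level. Only the anchors are passed on, so errors do not accumulate.

\paragraph{Why the mixture student is hard to train.}
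We take the centers to be tiny multiples of the solutions of a constraint system. Polynomially many samples reveal only a constant number of moments of the centers. With a secret-sharing encoding, in the style of~\cite{DFK92,ISW03}, these moments can be computed without knowing any solution. Yet any \emph{positive} mixture that fits the data has a center that rounds to a solution.

\subsection{Preliminaries}

\paragraph{Mixtures of Gaussians.}
Let $\phi$ be the standard Gaussian density on $\R^d$ and $\phi_\mu=\phi(\cdot-\mu)$. We allow general mixing weights $\pi_1,\dots,\pi_K$, and call the mixture \emph{uniform} if it has the form~\eqref{eq:mixture}. We assume that $K\ge3$ and $B\ge1$ are known, and we set $R=B\sqrt d$. Running times of learning algorithms count real arithmetic operations, with exponentials, Gaussian sampling and singular value decompositions as primitives.

\paragraph{Diffusion models.}
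For $X_0\sim q$ and an independent $Z\sim\N(0,\Id)$, let $X_t=e^{-t}X_0+\beta_tZ$, where $\beta_t=\sqrt{1-e^{-2t}}$. The density of $X_t$ is $q_t=\sum_i\pi_i\phi_{\mu_i}$ with $\mu_i=e^{-t}\mu_i^*$. The noise level in $\mu_i$ will be clear from context. We write $\phi_i=\phi_{\mu_i}$, and $\E_i$ for expectation given that the sample comes from component $i$. The score is
\[
\nabla\ln q_t(x)=D^*(x)-x,\qquad D^*=\frac{1}{q_t}\sum_i\pi_i\phi_i\,\mu_i .
\]
We write every student as $s(x)=D(x)-x$ and call $D$ its \emph{denoiser}. With $Y_t=X_t-Z/\beta_t$, the DDPM objective and the score error are
\[
L_t(D)=\E\|s(X_t)+Z/\beta_t\|^2=\E\|D(X_t)-Y_t\|^2,\qquad
\err_t(D)=\E\|D(X_t)-D^*(X_t)\|^2 .
\]

\begin{lemma}\label{lem:label}
Given component $i$, the vectors $X_t\sim\N(\mu_i,\Id)$ and $Y_t\sim\N(\mu_i,\sigma_t^2\Id)$ are independent, where $\sigma_t^2=1/(e^{2t}-1)\le1/(2t)$. In particular, $L_t(D)-\err_t(D)$ does not depend on $D$.
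\end{lemma}
\begin{proof}
Write $X_0=\mu_i^*+Z'$. Then $X_t-\mu_i=e^{-t}Z'+\beta_tZ$ and $Y_t-\mu_i=e^{-t}Z'-e^{-2t}Z/\beta_t$. These jointly Gaussian vectors are uncorrelated and have the stated variances. Hence $\E[Y_t\mid X_t]=D^*(X_t)$.
\end{proof}

\paragraph{Views.}
Given $x,a\in\R^d$ and independent standard Gaussian vectors $z_1,\dots,z_m$ with average $\bar z$, the \emph{$m$ views of $x$ around $a$} are
\begin{equation}\label{eq:views}
g_\ell=\frac{x-a}{\sqrt m}+z_\ell-\bar z,\qquad \ell=1,\dots,m .
\end{equation}
They sum to $\sqrt m\,(x-a)$. If $x\sim\N(\mu,\Id)$, a covariance computation shows that they are independent with law $\N((\mu-a)/\sqrt m,\Id)$. We write $\tilde g=(1,g)\in\R^{d+1}$. We write $\gamma$ for the law of $M$ independent standard Gaussian vectors in $\R^d$, where $M$ is the depth of the student defined next.

\section{Mixtures of $K$ Gaussians with no separation}

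\subsection{Result and algorithm}\label{sec:result}

\paragraph{Hidden layers.}
Let $k=2K+1$ and $n_0=k(d+1)$. Each anchor $a$ has matrices $W_1,\dots,W_M\in\R^{k\times n_0}$ with orthonormal rows. On inputs $g_1,\dots,g_M$ they compute
\begin{equation}\label{eq:trunk}
h_0=e_1\in\R^k,\qquad u_\ell=h_{\ell-1}\otimes\tilde g_\ell,\qquad h_\ell=W_\ell u_\ell .
\end{equation}
In the final network the inputs are the $M$ views of $x$ around $a$, with $z_1,\dots,z_M$ drawn once and frozen as random biases. Call the output $h^a(x)$. The feature vector is the concatenation
\[
F(x)=\Big(\sqrt{\phi_a(x)}\;\big(1,h^a(x)\big)\Big)_{a\in\mathcal S}.
\]

\paragraph{Output layer.}
Let $o_1,\dots,o_{2d}$ be the vectors $\pm Re_1,\dots,\pm Re_d$. Their convex hull contains every $\mu_i$. The parameters $A=(A_1,\dots,A_{2d})$ range over the convex set $\mathcal A=\{A_c\succeq0,\ \sum_c\tr A_c\le1\}$, and
\begin{equation}\label{eq:head}
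D_A(x)=\frac{\sum_cp_c(x)\,o_c}{\sum_cp_c(x)},\qquad p_c=F^\top A_cF+\frac{\tau}{2d}\|F\|^2 ,
\end{equation}
where $\tau\in(0,1)$ is small. If we keep only the constant features and take $A_c$ diagonal and $\tau=0$, this is a softmax over the anchors, as in the mixture student.

\paragraph{Training.}
Suppose $W_1,\dots,W_{\ell-1}$ have been set. For each training sample, form $4M$ views of $X_t$ around $a$ with fresh noise. Let $u$ be the vector $u_\ell$ in~\eqref{eq:trunk} computed from views $1,\dots,\ell$, and let $u'$ be the same vector computed from views $M+1,\dots,M+\ell$. Let $\xi=M^{-1/2}\sum_{j>2M}g_j$, and let $\bar u=u\cdot\min(1,\Lambda/\|u\|)$ denote clipping. Draw $G\in\R^{k\times n_0}$ with independent standard Gaussian entries. We attach an auxiliary output layer and take one projected gradient step from zero:
\begin{equation}\label{eq:step}
D_W=a+\ip{W\bar u}{G\bar u'}\,\xi,\qquad
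W_\ell=\Pi\Big(-\nabla_W\widehat L_t(D_W)\big|_{W=0}\Big).
\end{equation}
Here $\widehat L_t$ is the DDPM objective on a fresh batch of $n$ samples. The map $\Pi$ projects onto matrices with orthonormal rows: it sends a thin singular value decomposition $U\Sigma V^\top$ to $UV^\top$. The step size is thus irrelevant.

Once the hidden layers are set, we train $A$ by $T$ steps of projected SGD on $L_t(D_A)$, starting from $A=0$ and using one fresh sample per step.

\begin{theorem}\label{thm:score}
Let $q$ be a uniform mixture, $t>0$ and $\eps,\delta\in(0,1)$. With the parameters in Appendix~\ref{app:main}, Algorithm~\ref{alg:main} has time and sample complexity $\poly(d,K,B,1/\eps,1/\delta,1+1/t)$. With probability at least $1-\delta$ its output satisfies
\[
\E\|s(X_t)-\nabla\ln q_t(X_t)\|^2\le\eps .
\]
\end{theorem}

\begin{corollary}\label{cor:sample}
Run with the scores from Theorem~\ref{thm:score}, the DDPM sampler has output law within total variation distance $\eps$ of $q$, with probability at least $1-\delta$ over training. The total time is $\poly(d,K,B,1/\eps,1/\delta)$.
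\end{corollary}

\subsection{Proof outline of Theorem~\ref{thm:score}}

The lemmas below are proved in Appendix~\ref{app:score}. The first two allow arbitrary weights.

\paragraph{Part I: The hidden layers span the nearby components.}
Fix an anchor $a$, and put
\[
\nu_i=\mu_i-a,\qquad v_i=\frac{\nu_i}{2\sqrt M},\qquad
\Psi_i(g_1,\dots,g_M)=\prod_{\ell=1}^M\exp\big(\ip{v_i}{g_\ell}-\|v_i\|^2\big).
\]
On the $M$ views of $x$ around $a$, the function $\Psi_i$ equals $\sqrt{\phi_i(x)/\phi_a(x)}$.

\begin{lemma}\label{lem:trunk}
Let $\|a\|\le2R$, $r\ge1$, $\alpha,\kappa\in(0,1)$ and $M=\lceil r^4/\alpha\rceil$. There are $\Lambda$ and $n$, polynomial in $d,K,B,1+1/t,e^{r^2},1/\alpha$ and $1/\kappa$, for which the steps~\eqref{eq:step} have the following property. For every $i$ with $\pi_i\ge\kappa$ and $\alpha\le\|\nu_i\|^2\le r^2$, there is $b_i\in\R^k$, depending on the trained layers, such that $\|b_i\|\le1$ and
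\[
\E\,\big\|\Psi_i-\ip{b_i}{h_M}\big\|_{L^2(\gamma)}^2\le\alpha .
\]
The expectation is over the training.
\end{lemma}

\paragraph{Part II: SGD trains the output layer.}

\begin{lemma}\label{lem:head}
Let $F$ be a nowhere vanishing feature map with $\int\|F\|^2\,dx\le N$, where $N\ge1$. Suppose there are vectors $b_i$ with $\|b_i\|\le1$ and
\begin{equation}\label{eq:span}
\sum_i\pi_i\int\big(\sqrt{\phi_i}-\ip{b_i}{F}\big)^2dx\le\tau^6 .
\end{equation}
Then there is $A^*\in\mathcal A$ such that every $A\in\mathcal A$ satisfies
\begin{equation}\label{eq:quasi}
\err_t(D_A)^2\le16R^2N\,\ip{\nabla_AL_t(D_A)}{A-A^*}+3000R^4N^2\tau .
\end{equation}
After $T=\poly(d,B,1+1/t,1/\tau)$ steps of projected SGD, a uniformly random iterate satisfies $\E\,\err_t(D_A)\le60R^2N\sqrt\tau$.
\end{lemma}

\paragraph{Part III: Denoised samples are anchors.}

\begin{lemma}\label{lem:denoise}
For a uniform mixture, with $\Delta_{ij}=\|\mu_i-\mu_j\|$,
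\[
\E_i\|D^*(X_t)-\mu_i\|^2\le\sum_{j\ne i}\Delta_{ij}^2e^{-\Delta_{ij}^2/8}
\qquad\text{and}\qquad
\E_i\|D^*(X_t)-\mu_i\|^2\le16\ln K .
\]
\end{lemma}

Lowering $t$ by $\ln2$ doubles the centers. So we may take $r=O(\sqrt{\log K})$ at every level, and the factor $e^{r^2}$ in Lemma~\ref{lem:trunk} is polynomial.

\section{Extensions: parameter recovery and arbitrary weights}

\subsection{Recovering the centers at optimal separation}

For $\theta=(\theta_1,\dots,\theta_K)$, the mixture student of~\cite{SCK23} has denoiser
\begin{equation}\label{eq:student}
D_\theta(x)=\sum_jw_j(x)\,\theta_j,\qquad w_j=\frac{\phi_{\theta_j}}{\sum_l\phi_{\theta_l}} .
\end{equation}

\begin{theorem}\label{thm:param}
There is an absolute constant $C$ with the following property. Let $q$ be a uniform mixture with $\|\mu_i^*-\mu_j^*\|\ge C\sqrt{\ln K}$ for all $i\ne j$, and let $\eps\in(0,1)$. Run Algorithm~\ref{alg:main} at $t=1$, initialize the mixture student at denoised samples, and run projected SGD on $L_1(D_\theta)$. With probability at least $9/10$, this recovers every center to within $\eps$, up to a permutation. The time and sample complexity are $\poly(d,K,B)/\eps^2$.
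\end{theorem}

Under separation, the first bound in Lemma~\ref{lem:denoise} places denoised samples very close to the centers. In that neighborhood, the DDPM gradient of the mixture student points toward the truth. Appendix~\ref{app:param} gives the details.

\subsection{Arbitrary mixing weights}

A very light component may have no anchor, and it can then bias the denoiser on a slightly heavier component. To stop this effect from compounding across levels, we compute the new anchors directly from the hidden layers.

\begin{theorem}\label{thm:weights}
Theorem~\ref{thm:score} and Corollary~\ref{cor:sample} hold for arbitrary mixing weights, with no dependence on the smallest weight, if line~\ref{line:anchors} of Algorithm~\ref{alg:main} is replaced by the update in Appendix~\ref{app:weights}.
\end{theorem}

\section{Hardness of training the mixture student}

\begin{theorem}\label{thm:hard}
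Fix $t\ge0$. Suppose a randomized algorithm is given $d,K,\eps$ and samples from an arbitrary uniform mixture $q$ with $B=1$, and runs in time $\poly(d,K,1/\eps)$. Suppose that with probability at least $2/3$ it outputs the weights $\omega_j>0$ and centers $m_j$ of a mixture $p=\sum_j\omega_j\phi_{m_j}$ such that
\[
\E\|\nabla\ln p(X_t)-\nabla\ln q_t(X_t)\|^2\le\eps\qquad\text{or}\qquad\TV(p,q_t)\le\eps .
\]
Then $\mathsf{NP}=\mathsf{RP}$.
\end{theorem}

The number of components of $p$ is limited only by the running time. The first alternative covers every way of training the mixture student. The second, with $t=0$, is proper density estimation. The hard instances have very close, possibly repeated, centers, so there is no conflict with Theorem~\ref{thm:param}. The proof is in Appendix~\ref{app:hard}.

\appendix

\paragraph{Roadmap.}
Appendix~\ref{app:score} proves Theorem~\ref{thm:score} and Corollary~\ref{cor:sample}. Appendices~\ref{app:param} and~\ref{app:weights} prove the two extensions. Appendix~\ref{app:hard} proves the hardness result and is independent of the others.

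\section{Learning the score with no separation}\label{app:score}

\subsection{Hidden layers: proof of Lemma~\ref{lem:trunk}}

Fix $i$, and write $v=v_i$, $\tilde v=(1,v)$ and $\hat v=\tilde v/\|\tilde v\|$. Unrolling~\eqref{eq:trunk} gives
\[
h_\ell=U_\ell(\tilde g_1\otimes\dots\otimes\tilde g_\ell),\qquad U_0=e_1,\quad U_\ell=W_\ell(U_{\ell-1}\otimes\Id).
\]
Each $U_\ell$ has $k$ rows and operator norm at most $1$. Under $\gamma$ we have $\E[\tilde g\tilde g^\top]=\Id$, so the map $\psi\mapsto\ip{\psi}{\tilde g_1\otimes\dots\otimes\tilde g_\ell}$ is an isometry into $L^2(\gamma)$. In particular, whatever the trained layers are,
\begin{equation}\label{eq:second}
\E_\gamma\|h_\ell\|^2\le k,\qquad\E_\gamma\|u_\ell\|^2\le n_0 .
\end{equation}

\paragraph{Step 1: reduction to one layer.}
The functions $\Psi_i$ and $\prod_\ell\ip{\hat v}{\tilde g_\ell}$ are unit vectors in $L^2(\gamma)$. Their inner product is
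\[
\Big(e^{-\|v\|^2/2}\sqrt{1+\|v\|^2}\Big)^M\ge e^{-M\|v\|^4/4},
\]
so their squared distance is at most $M\|v\|^4/2\le r^4/(32M)\le\alpha/32$.

Let $y_\ell=U_\ell\hat v^{\otimes\ell}$, so that $y_\ell=W_\ell(y_{\ell-1}\otimes\hat v)$. Let $P_\ell=\Id-W_\ell^\top W_\ell$ be the projection onto the kernel of $W_\ell$. Then
\[
\|y_\ell\|^2=\|y_{\ell-1}\|^2-\lambda_\ell,\qquad\text{where }\lambda_\ell=\|P_\ell(y_{\ell-1}\otimes\hat v)\|^2 .
\]
Take $b_i=y_M$. Since $U_M$ is a contraction, $\|\hat v^{\otimes M}-U_M^\top y_M\|^2\le1-\|y_M\|^2=\sum_\ell\lambda_\ell$. By the isometry,
\[
\|\Psi_i-\ip{b_i}{h_M}\|_{L^2(\gamma)}^2\le\frac{\alpha}{16}+2\sum_{\ell=1}^M\lambda_\ell .
\]
It suffices to show that $\E\lambda_\ell\le\alpha/(4M)$. Condition on $W_1,\dots,W_{\ell-1}$, and let $m_j=\E_j\bar u$ for each component $j$.

\paragraph{Step 2: clipping has little effect on component $i$.}
Given component $i$, the $4M$ training views are independent with law $\N(v,\Id)$. Hence $\E_iu=\|\tilde v\|^\ell\,y_{\ell-1}\otimes\hat v$, and $\|\tilde v\|\ge1$ gives
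\begin{equation}\label{eq:lambda}
\lambda_\ell\le\|P_\ell\,\E_iu\|^2\le2\|P_\ell m_i\|^2+2\|\E_iu-m_i\|^2 .
\end{equation}
The density of the first $\ell$ views with respect to $\gamma$ has $L^4(\gamma)$ norm $e^{3\ell\|v\|^2/2}\le e^{3r^2/8}$. H\"older's inequality with exponents $(2,4,4)$, Markov's inequality and~\eqref{eq:second} yield
\[
\|\E_iu-m_i\|\le\E_i\big[\|u\|\,\mathbf 1\{\|u\|>\Lambda\}\big]\le n_0^{1/2}\,e^{3r^2/8}\,(n_0/\Lambda^2)^{1/4}.
\]
With $\Lambda=16Mn_0^{3/2}e^{r^2}/\alpha$, the last term of~\eqref{eq:lambda} is at most $\alpha/(8M)$.

\paragraph{Step 3: the gradient has rank at most $K$.}
The negative gradient in~\eqref{eq:step} is $2G\widehat H$, where $\widehat H$ is the batch average of $\ip{Y_t-a}{\xi}\,\bar u'\bar u^\top$. Given component $j$, the vectors $Y_t,\xi,u,u'$ are independent by Lemma~\ref{lem:label} and~\eqref{eq:views}. Moreover $\xi\sim\N(\nu_j,2\,\Id)$, and $u'$ has the same law as $u$. Therefore
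\[
H:=\E\widehat H=\sum_{j=1}^K\pi_j\|\nu_j\|^2\,m_jm_j^\top .
\]
This matrix is positive semidefinite of rank at most $K$, however far the other components are from $a$. Since $\|\nu_j\|\le3R$,
\[
\E\|\widehat H-H\|_F^2\le\Lambda^4V/n,\qquad\text{where }V=(9R^2+d\sigma_t^2)(9R^2+2d).
\]

The row space of $W_\ell$ contains that of $G\widehat H$. So $G\widehat HP_\ell=0$, and $GHP_\ell=G(H-\widehat H)P_\ell$. Let the $k'\le K$ columns of $Q$ be an orthonormal basis of the range of $H$. Then $GQ$ is a $k\times k'$ standard Gaussian matrix, and
\[
\|HP_\ell\|\le\|(GQ)^+\|_F\,\|G\|_F\,\|\widehat H-H\|_F .
\]
The mean of the inverse Wishart law gives $\E\|(GQ)^+\|_F^2=k'/(k-k'-1)\le1$; see~\cite[Proposition~10.1]{HMT11}. The batch is independent of $G$, so Cauchy--Schwarz gives $\E\|HP_\ell\|\le\Lambda^2\sqrt{kn_0V/n}$. Finally, $H\succeq\kappa\alpha\,m_im_i^\top$ implies
\[
\kappa\alpha\,\|P_\ell m_i\|^2\le\|P_\ell HP_\ell\|\le\|HP_\ell\| .
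\]
For $n\ge kn_0V\big(16M\Lambda^2/(\kappa\alpha^2)\big)^2$ we get $2\,\E\|P_\ell m_i\|^2\le\alpha/(8M)$. With~\eqref{eq:lambda}, this proves the lemma.\qed

\subsection{Output layer: proof of Lemma~\ref{lem:head}}

In this proof $q$ stands for $q_t$. Write each center as a convex combination $\mu_i=\sum_c\lambda_{ic}o_c$, and define
\[
A_c^*=\sum_i\pi_i\lambda_{ic}\,b_ib_i^\top,\qquad
q_c=\sum_i\pi_i\lambda_{ic}\,\phi_i,\qquad
e_0=\sum_c|F^\top A_c^*F-q_c| .
\]
Then $A^*\in\mathcal A$, $\sum_cq_c=q$ and $\sum_cq_co_c=qD^*$. Let $\eta_i=\|\sqrt{\phi_i}-\ip{b_i}{F}\|_{L^2}$. By Cauchy--Schwarz and~\eqref{eq:span},
\begin{equation}\label{eq:e0}
\int e_0\le\sum_i\pi_i\int\big|\ip{b_i}{F}^2-\phi_i\big|\le\sum_i\pi_i\,\eta_i(2+\eta_i)\le3\tau^3 .
\end{equation}

Fix $A\in\mathcal A$. Write $D=D_A$, $p=\sum_cp_c$ and $\Delta=\|D-D^*\|\le2R$. Let $p_c^*$ be the functions in~\eqref{eq:head} for $A^*$. Both $p$ and $\sum_cp_c^*$ lie between $\tau\|F\|^2$ and $2\|F\|^2$. Since $\sum_cp_c(o_c-D)=0$, the derivative of $D_A(x)$ in the direction $A-A^*$ is
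\begin{equation}\label{eq:Ddot}
\dot D=\frac1p\sum_cp_c^*\,(D-o_c)=\frac qp\,(D-D^*)+\frac1p\sum_c(p_c^*-q_c)(D-o_c).
\end{equation}
By Lemma~\ref{lem:label}, $\ip{\nabla_AL_t}{A-A^*}=\int2q\,\ip{D-D^*}{\dot D}$. We split this integral according to the set $\Omega=\{e_0\le\tau\|F\|^2\}$.

On $\Omega$, the quantity $e:=\sum_c|p_c^*-q_c|$ is at most $2\tau\|F\|^2$. The second form of~\eqref{eq:Ddot} gives
\[
2q\,\ip{D-D^*}{\dot D}\ge\frac{2q^2\Delta^2-4Rq\Delta e}{p}\ge\frac{q^2\Delta^2-4R^2e^2}{p}\ge\frac{q^2\Delta^2}{p}-16R^2\tau\|F\|^2 .
\]
Off $\Omega$, we have $q\le\|F\|^2+e_0\le2e_0/\tau$, so $\int_{\Omega^c}q\le6\tau^2$ by~\eqref{eq:e0}. The first form of~\eqref{eq:Ddot} gives $\|\dot D\|\le4R/\tau$. Hence $\Omega^c$ contributes at least $-96R^2\tau$. Altogether,
\[
\int_\Omega\frac{q^2\Delta^2}{p}\le\ip{\nabla_AL_t}{A-A^*}+112R^2N\tau .
\]
By Cauchy--Schwarz,
\[
\Big(\int_\Omega q\Delta^2\Big)^2\le\int p\Delta^2\cdot\int_\Omega\frac{q^2\Delta^2}{p}\le8R^2N\int_\Omega\frac{q^2\Delta^2}{p}.
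\]
Also $\err_t(D)\le\int_\Omega q\Delta^2+24R^2\tau^2$. Squaring this and using $(x+y)^2\le2x^2+2y^2$ proves~\eqref{eq:quasi}.

The one-sample gradient with respect to $A_c$ is $2\ip{D-Y_t}{o_c-D}\,FF^\top/p$. The full stochastic gradient therefore has second moment at most
\[
\Gamma^2:=32dR^2(4R^2+d\sigma_t^2)/\tau^2 .
\]
Take $T\ge\Gamma^2/\tau^2$ and step size $\eta=1/(\Gamma\sqrt T)$. Projection onto $\mathcal A$ takes one eigendecomposition per block and does not increase the distance to $A^*$. So the iterates satisfy
\[
\E\|A^{(j+1)}-A^*\|_F^2\le\E\|A^{(j)}-A^*\|_F^2-2\eta\,\E\ip{\nabla_AL_t(D_{A^{(j)}})}{A^{(j)}-A^*}+\eta^2\Gamma^2 .
\]
Sum over $j$ and use $\|A^*\|_F\le1$. The expected inner product at a uniformly random iterate is at most $\Gamma/\sqrt T\le\tau$. By~\eqref{eq:quasi}, $\E\,\err_t(D_A)^2\le3016R^4N^2\tau$, and Jensen's inequality finishes the proof.\qed

\subsection{Anchors: proof of Lemma~\ref{lem:denoise}}

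The posterior weights $w_j^*=\phi_j/\sum_l\phi_l$ satisfy $w_j^*\le\min(1,\phi_j/\phi_i)\le\sqrt{\phi_j/\phi_i}$. Hence $\E_iw_j^*\le e^{-\Delta_{ij}^2/8}$. By convexity, $\|D^*-\mu_i\|^2\le\sum_jw_j^*\Delta_{ij}^2$, which gives the first bound.

For the second, the terms with $\Delta_{ij}^2\le8\ln K$ contribute at most $8\ln K$ in total, because the weights sum to one. The function $ue^{-u/8}$ decreases for $u\ge8$, so each remaining term contributes at most $8\ln K/K$.\qed

\subsection{Proof of Theorem~\ref{thm:score} and Corollary~\ref{cor:sample}}\label{app:main}

Let $\delta'=\delta/(5j_*+5)$ and $\eps'=\min(\eps,1/K)$. Given a bound $J$ on the number of anchors, set
\begin{equation}\label{eq:params}
N=\frac{J(k+1)}{\delta'},\qquad\tau=\Big(\frac{\eps'\delta'}{60R^2N}\Big)^2,\qquad\alpha=\frac{\delta'\tau^6}{2}.
\end{equation}
Given also $r$ and $\kappa$, take $M,\Lambda,n,T$ from Lemmas~\ref{lem:trunk} and~\ref{lem:head}. We say that $\mathcal S$ is a \emph{cover} at a given noise level if it consists of at most $J$ points of norm at most $2R$, and every center with $\pi_i\ge\kappa$ is within $r$ of one of them.

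\begin{lemma}\label{lem:level}
Suppose $\mathcal S$ is a cover at level $t'$, and the components with $\pi_i<\kappa$ have total weight at most $\tau^6/2$. Then lines~\ref{line:trunk} and~\ref{line:head} return $D$ with $\err_{t'}(D)\le\eps'$, with probability at least $1-3\delta'$.
\end{lemma}
\begin{proof}
If $x\sim\phi_a$ and the biases are random, the views of $x$ around $a$ have law $\gamma$. So~\eqref{eq:second} gives $\E\int\|F\|^2\le J(k+1)$.

Let $\pi_i\ge\kappa$, and let $a$ be an anchor within $r$ of $\mu_i$. If $\|\nu_i\|^2\ge\alpha$, pad the vector $b_i$ of Lemma~\ref{lem:trunk} with zeros. The same change of variables gives $\E\int(\sqrt{\phi_i}-\ip{b_i}{F})^2\le\alpha$. If $\|\nu_i\|^2<\alpha$, let $b_i$ select the coordinate $\sqrt{\phi_a}$. The error is then $2-2e^{-\|\nu_i\|^2/8}\le\alpha$. For $\pi_i<\kappa$, take $b_i=0$, which contributes $\pi_i$ to~\eqref{eq:span}.

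By Markov's inequality, the hypotheses of Lemma~\ref{lem:head} hold with probability at least $1-2\delta'$. In that case $\E\,\err_{t'}(D)\le\eps'\delta'$, and we apply Markov's inequality once more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:score}]
Take $\kappa=1/K$, $r=17\sqrt{\ln K}$ and $J=\lceil2K\ln(K/\delta')\rceil$. All parameters are then polynomial. At the first level every center has norm at most $1$, so $\{0\}$ is a cover.

Suppose $\mathcal S$ is a cover at level $t'$ and $\err_{t'}(D)\le\eps'$. By Lemma~\ref{lem:denoise}, for every $i$,
\[
\E_i\|D(X_{t'})-\mu_i\|^2\le32\ln K+2K\eps'\le34\ln K .
\]
So a fresh sample $x$ satisfies $\|2D(x)-2\mu_i\|^2\le272\ln K\le r^2$ with probability at least $1/(2K)$. The points $2\mu_i$ are the centers at level $t'-\ln2$, and $\|2D(x)\|\le2R$. Thus line~\ref{line:anchors} produces a cover for the next level with probability at least $1-K(1-\frac1{2K})^J\ge1-\delta'$. Lemma~\ref{lem:level} and a union bound over the $j_*+1$ levels complete the proof.
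\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sample}]
We use~\cite[Theorem~2]{CCL23}, which states the following. Suppose all scores $\nabla\ln q_t$ are $L$-Lipschitz with $L\ge1$, and $m_2^2=\E\|X_0\|^2$ is finite. Run the sampler with horizon $t_{\max}$ and step $h\lesssim1/L$, using scores of squared error at most $\eps_0^2$ at the times $h,2h,\dots,t_{\max}$. Then its total variation error is
\[
O\Big(\sqrt{\mathrm{KL}(q\,\|\,\phi)}\,e^{-t_{\max}}+\big(L\sqrt{dh}+Lm_2h+\eps_0\big)\sqrt{t_{\max}}\Big).
\]
Here $\nabla^2\ln q_t+\Id$ is the posterior covariance of the center, so we may take $L=B^2$. Also $m_2^2\le d+B^2$ and $\mathrm{KL}(q\,\|\,\phi)\le B^2/2$. Take $t_{\max}$ logarithmic and $h,\eps_0$ inverse polynomial, and apply Theorem~\ref{thm:score} at each of the $t_{\max}/h$ times.
\end{proof}

\section{Recovering the centers at optimal separation}\label{app:param}

Throughout this appendix $t=1$ and $\theta^*=(\mu_1,\dots,\mu_K)$. Thus $\Delta_{ij}\ge e^{-1}C\sqrt{\ln K}$ for $i\ne j$.

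\begin{lemma}\label{lem:local}
If $C$ is large enough and $\|\theta-\theta^*\|_F\le1$, then
$\ip{\nabla_\theta L_1(D_\theta)}{\theta-\theta^*}\ge\|\theta-\theta^*\|_F^2/K$.
\end{lemma}
\begin{proof}
Let $v=(v_1,\dots,v_K)$ with $\|v\|_F=1$. Let $\dot D_\theta$ be the derivative of~\eqref{eq:student} in the direction $v$. Put $c_j=\ip{x-\theta_j}{v_j}$ and $\bar c=\sum_jw_jc_j$. For any $i$,
\begin{equation}\label{eq:jac}
\dot D_\theta-v_i=\sum_{j\ne i}w_j\big[v_j-v_i+(c_j-\bar c)(\theta_j-\theta_i)\big].
\end{equation}
Write $\|\cdot\|_p$ for the $L^p(\phi_i)$ norm. For $j\ne i$, the bound $w_j\le\sqrt{\phi_{\theta_j}/\phi_{\theta_i}}$ gives
\[
\E_iw_j\le\exp\Big(\frac{\|\theta_j-\theta_i\|^2}{8}-\frac{\|\theta_j-\mu_i\|^2}{4}+\frac{\|\theta_i-\mu_i\|^2}{4}\Big)
\le e^{-\Delta_{ij}^2/8+\Delta_{ij}+1/2}\le e^{-\Delta_{ij}^2/10}.
\]
Hence $\|w_j\|_p\le e^{-\Delta_{ij}^2/(10p)}$. Also $\|c_j\|_8\le\Delta_{ij}+3$ for all $j$, including $j=i$. It follows that
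\[
\|\bar c\|_4\le3+\sum_{j\ne i}e^{-\Delta_{ij}^2/80}(\Delta_{ij}+3)\le4 .
\]
By~\eqref{eq:jac} and H\"older's inequality, for large $C$,
\begin{equation}\label{eq:jacbound}
\|\dot D_\theta-v_i\|_2\le\sum_{j\ne i}e^{-\Delta_{ij}^2/40}\big[2+(\Delta_{ij}+7)(\Delta_{ij}+2)\big]\le\frac1{10\sqrt K}.
\end{equation}

Now write $\theta-\theta^*=\rho v$ with $\rho=\|\theta-\theta^*\|_F$, and let $\theta(s)=\theta^*+s\rho v$. Then $D_\theta-D^*=\rho\int_0^1\dot D_{\theta(s)}\,ds$, and~\eqref{eq:jacbound} holds at every $\theta(s)$. Using $\sum_i\|v_i\|\le\sqrt K$,
\[
\ip{\nabla_\theta L_1}{\theta-\theta^*}=2\rho^2\int_0^1\E\ip{\dot D_{\theta(s)}}{\dot D_\theta}\,ds
\ge\frac{2\rho^2}{K}\sum_i\Big(\|v_i\|^2-\frac{\|v_i\|}{5\sqrt K}-\frac1{100K}\Big)\ge\frac{\rho^2}{K}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
Run Algorithm~\ref{alg:main} with accuracy $K^{-20}/4$ and failure probability $1/100$. For large $C$, Lemma~\ref{lem:denoise} shows that the mean squared distance from $D(X_1)$ to the center of $X_1$ is at most $K^{-20}$.

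Denoise $\lceil K\ln(100K)\rceil$ fresh samples. With probability at least $0.98$, every component occurs, and every denoised sample is within $1/(2\sqrt K)$ of its center. A maximal subset with pairwise distances greater than $1$ then has exactly one point per component. Call this subset $\theta^{\mathrm{init}}$. After relabeling, $\|\theta^{\mathrm{init}}-\theta^*\|_F\le1/2$.

Run SGD from $\theta^{(2)}=\theta^{\mathrm{init}}$ with step size $K/j$ at step $j\ge2$, projecting onto the Frobenius ball of radius $1/2$ around $\theta^{\mathrm{init}}$. This ball contains $\theta^*$, and Lemma~\ref{lem:local} applies throughout it. On the ball, $\|\dot D_\theta(x)\|\le1+2(B+1)(\|x\|+B+1)$. So the stochastic gradients have second moment at most some $\Gamma^2=\poly(d,B)$. The errors $a_j=\E\|\theta^{(j)}-\theta^*\|_F^2$ satisfy
\[
a_{j+1}\le(1-2/j)\,a_j+K^2\Gamma^2/j^2 ,
\]
and by induction $a_j\le\max(2,K^2\Gamma^2)/j$. After $\poly(d,K,B)/\eps^2$ steps, Markov's inequality shows that $e\,\theta^{(j)}$ is within $\eps$ of $(\mu_1^*,\dots,\mu_K^*)$, except with probability $1/100$.
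\end{proof}

\section{Arbitrary mixing weights}\label{app:weights}

Fix an anchor $a$ and its trained layers. Define a probability density $P$ on $(g_1,\dots,g_M)$ by $P\propto\|h_M\|^2\prod_\ell\phi(g_\ell)$; if $U_M=0$, take $P=\gamma$. Its conditional laws are easy to compute. Split $W_\ell$ into $k\times k$ blocks $W_{\ell,0},\dots,W_{\ell,d}$, one for each coordinate of $\tilde g_\ell$, and set
\[
E_M=\Id,\qquad E_{\ell-1}=\sum_{j=0}^dW_{\ell,j}^\top E_\ell W_{\ell,j}.
\]
The marginal density of $g_1,\dots,g_\ell$ is proportional to $h_\ell^\top E_\ell h_\ell\prod_{j\le\ell}\phi(g_j)$. So the conditional density of $g_\ell$ given the earlier views is $p_\ell(g)=\phi(g)\,\tilde g^\top S_\ell\,\tilde g$, for an explicit $S_\ell\succeq0$ of trace one. Let $\bar g_\ell$ be its mean, which can be read off from the first row of $S_\ell$.

\begin{lemma}\label{lem:readout}
Suppose $\|\nu_i\|^2\le M$ and $\|\Psi_i-\ip{b}{h_M}\|^2_{L^2(\gamma)}\le1/100$ for some $\|b\|\le1$. Let $g_1,\dots,g_M$ be the views around $a$ of a sample from $\phi_i$. With probability at least $1/2$, some $\ell$ satisfies
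\[
\|a+\sqrt M\,\bar g_\ell-\mu_i\|^2\le20\ln(8\sqrt k).
\]
\end{lemma}
\begin{proof}
The views have law $Q=\Psi_i^2\gamma$ and are independent with density $f=\phi_{2v_i}$. By~\eqref{eq:second}, $P/\gamma\ge\ip{b}{h_M}^2/k$. On the event $\ip{b}{h_M}<\Psi_i/2$ we have $\Psi_i^2\le4(\Psi_i-\ip{b}{h_M})^2$, so this event has $Q$-probability at most $0.04$. Outside it, $P/Q\ge1/(4k)$.

Let $\rho_\ell=\int\sqrt{p_\ell f}$. The product $\prod_\ell\rho_\ell^{-1}\sqrt{p_\ell(g_\ell)/f(g_\ell)}=\sqrt{P/Q}\,\prod_\ell\rho_\ell^{-1}$ has mean one under $Q$. It is therefore at most $4$ with probability at least $3/4$. When both good events hold,
\[
\sum_\ell(1-\rho_\ell)\le\sum_\ell\ln(1/\rho_\ell)\le\ln(8\sqrt k).
\]
For a unit vector $u$, the second moment of $\ip ug$ is at most $3$ under $p_\ell$ and at most $2$ under $f$. By Cauchy--Schwarz,
\[
\ip{u}{\bar g_\ell-2v_i}^2\le\int\ip ug^2\big(\sqrt{p_\ell}+\sqrt f\big)^2\cdot\int\big(\sqrt{p_\ell}-\sqrt f\big)^2\le20(1-\rho_\ell).
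\]
So some $\ell$ has $M\|\bar g_\ell-2v_i\|^2\le20\ln(8\sqrt k)$. Since $2\sqrt M\,v_i=\mu_i-a$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Take $J=\lceil K+3K\ln(K/\delta')/\delta'\rceil$, and define $N,\tau,\alpha$ by~\eqref{eq:params}. Set
\[
\kappa=\frac{\tau^6}{2K},\qquad n_1=\Big\lceil\frac2\kappa\ln\frac K{\delta'}\Big\rceil,\qquad r^2=C_1\ln\frac{dKB}{\eps\delta},
\]
where $C_1$ is a large absolute constant. Note that $J$ does not depend on $\kappa$, and that all parameters are polynomial. Call a component \emph{heavy} if $\pi_i\ge\kappa$. At each level $t'>t$, update the anchors as follows.
\begin{enumerate}
\item Draw $n_1$ samples from $q_{t'}$. Form the points $a$ and $a+\sqrt M\,\bar g_\ell$ for all anchors $a$, all samples (with fresh views) and all $\ell$. Double these points and project them onto the ball of radius $B$. Call the results \emph{candidates}.
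\item Draw $n_1$ samples from $q_{t'-\ln2}$, and select the candidate nearest to each.
\item Let $\mathcal S$ be a maximal subset of the selected candidates with pairwise distances greater than $2r/3$.
\end{enumerate}
We show that this turns a cover into a cover for the next level, with probability at least $1-5\delta'$. Lemma~\ref{lem:level} at the last level then proves the theorem. The proof of Corollary~\ref{cor:sample} is unchanged.

Consider a heavy component and an anchor within $r$ of it. If $\|\nu_i\|\le1$, the anchor itself gives a candidate within $2$ of the new center. Otherwise, Lemma~\ref{lem:trunk} and Markov's inequality give the hypothesis of Lemma~\ref{lem:readout} for all such components at once, except with probability $100K\alpha\le\delta'$. Each sample in step 1 then succeeds for component $i$ with probability at least $\kappa/2$. So, except with a further probability $\delta'$, every heavy center $\mu$ of the next level has a candidate $c_0$ within $\rho=2\sqrt{20\ln(8\sqrt k)}$.

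Let $x\sim\N(\mu,\Id)$, and let $c$ be a candidate with $\|c-\mu\|>\rho$. If $x$ is at least as close to $c$ as to $c_0$, then a standard normal variable exceeds $(\|c-\mu\|-\rho)/2$. This has probability at most $\exp(-(\|c-\mu\|-\rho)^2/8)$. There are at most $J(1+n_1M)$ candidates. Hence, except with probability $\delta'$, each sample from a heavy component in step 2 selects a candidate within
\[
\rho+\sqrt{8\ln\big(J(1+n_1M)\,n_1/\delta'\big)}\le r/3
\]
of its center. The inequality holds for large $C_1$, since the square of the left side is $O(\ln\frac{dKB}{\eps\delta}+\ln r)$ with a constant independent of $C_1$.

Except with probability $\delta'$, every heavy component occurs in step 2. The expected number of samples from the other components is at most $K\kappa n_1\le3K\ln(K/\delta')$, so there are at most $J-K$ of them except with probability $\delta'$. Step 3 keeps at most one point per heavy component, so $|\mathcal S|\le J$. By maximality, every heavy center is within $r$ of $\mathcal S$.
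\end{proof}

\section{Hardness of training the mixture student}\label{app:hard}

We reduce from the following problem: decide whether a system $\Phi$ of quadratic equations over $\mathbb F_2$, each in at most three variables, has a solution. It is $\mathsf{NP}$-complete, because a NAND gate is the equation $x_3=1+x_1x_2$.

\subsection{An encoding whose marginals reveal nothing}

\begin{lemma}\label{lem:encode}
Fix an integer $\ell\ge1$. From $\Phi$ one can compute in polynomial time a system $\Phi'$ of at most $d$ constraints on $z\in\{0,1\}^d$, each on at most ten variables, and an integer $K$ with $d^4\le K\le d^{O_\ell(1)}$, such that:
\begin{enumerate}
\item[(a)] Any solution of $\Phi'$ yields a solution of $\Phi$.
\item[(b)] If $\Phi$ is satisfiable, there is a list of $K$ solutions of $\Phi'$ with the following property. For $z$ uniform on the list, the joint law of any $\ell$ coordinates can be computed in polynomial time from $\Phi$ alone.
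\end{enumerate}
\end{lemma}
\begin{proof}
Let $w=\ell+1$. Replace each variable $x_i$ by \emph{shares} $s_{i,1},\dots,s_{i,w}$, intended to sum to $x_i$. Using $x_i=x_i^2$, write each equation as $\sum_{i,j}c_{ij}x_ix_j=c_0$. For each equation take a copy of the $w\times w$ grid graph, with a variable $z_e$ on each edge. At each vertex $(a,b)$ impose the parity constraint
\[
\sum_{e\ni(a,b)}z_e=y_{a,b},\qquad\text{where }\ y_{a,b}:=\sum_{i,j}c_{ij}\,s_{i,a}s_{j,b}+c_0\,\mathbf 1\{a=b=1\}.
\]
This constraint involves at most four edges and six shares. A grid has at least as many edges as vertices, so there are at most $d$ constraints, where $d$ counts all shares and edges. Summing the constraints over a grid shows that $x_i=\sum_as_{i,a}$ satisfies its equation. This proves (a).

Now let $x$ solve $\Phi$. Choose the shares uniformly subject to summing to $x$. On each grid, the $y_{a,b}$ then sum to zero. Since the grid is connected, the valid edge assignments form a coset of its cycle space. Choose one uniformly, independently for each grid.

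Let $S$ be a set of at most $\ell$ variables. Give each of them an index in $\{1,\dots,w\}$: the share $s_{i,a}$ gets $a$, a horizontal edge gets its row, and a vertical edge gets its column. Let $I$ be the set of indices used, so $|I|<w$. The rows and columns with index outside $I$ contain no edge of $S$, and their union is connected. Hence every cut contained in $S$ has one side inside $I\times I$.

The cuts are exactly the linear functionals that vanish on the cycle space. So, given the shares, the edges of $S$ in each grid are uniform subject to the equations
\[
\sum_{e\in\partial U}z_e=\sum_{(a,b)\in U}y_{a,b}\qquad\text{for all }U\subseteq I\times I\text{ with }\partial U\subseteq S .
\]
These equations, and the shares in $S$, involve only shares with index in $I$. As $|I|<w$, such shares are independent and uniform whatever $x$ is. Thus the law of the variables in $S$ does not depend on $x$, and it can be computed by enumerating $O_\ell(1)$ bits.

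It remains to shrink the sample space. The random solution is a function of at most $d$ independent bits: $w-1$ shares per variable, and the edges outside a spanning tree of each grid. Each coordinate depends on at most $3w+w^2\le4w^2$ of these bits. So the laws of $\ell$ coordinates are unchanged if the bits are only $4w^3$-wise independent. Such bits are obtained by evaluating a uniform polynomial of degree less than $4w^3$ over the field with $2^{\lceil\log_2d\rceil}$ elements. This gives a list of $K=2^{4w^3\lceil\log_2d\rceil}$ solutions.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}

Suppose the algorithm runs in time $(dK/\eps)^{C}$ for an integer $C$. Apply Lemma~\ref{lem:encode} with $\ell=10004C+1$, and set $\eps=K^{-5000}$. The running time is then at most $K^{5002C}$, which is polynomial in the size of $\Phi$. Assume that $\Phi$ is satisfiable and large. Let $q$ be the uniform mixture with centers $z/K$, where $z$ ranges over the list in part (b). These centers have norm at most $K^{-1/2}$. Implicit constants below are absolute.

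\paragraph{Step 1: simulating samples.}
Let $P$ be the part of degree at most $\ell$ in the Hermite expansion of $q/\phi$. Its coefficients are given by the moments of the centers up to degree $\ell$, so we can compute it from $\Phi$. We have
\[
\|q/\phi-P\|_{L^2(\phi)}^2\le\sum_{m>\ell}\frac{K^{-m}}{m!}\le K^{-(\ell+1)} .
\]
Moreover, by convexity and the Gaussian tail bound,
\[
\int(q/\phi-2)_+\,\phi\le\max_{\|\mu\|^2\le1/K}\ \Pr_{x\sim\phi_\mu}\big[\phi_\mu(x)>2\phi(x)\big]=e^{-\Omega(K)} .
\]
Let $\bar P$ be $P$ clipped to $[0,2]$. Draw $x\sim\phi$ and accept it with probability $\bar P(x)/2$. This accepts about half the time, and an accepted point is within total variation distance $O(K^{-(\ell+1)/2})=O(K^{-5002C-1})$ of $q$. Polynomially many bits of precision suffice for this. Run on simulated samples, the algorithm therefore succeeds with probability at least $2/3-O(1/K)$. Let $p=\sum_j\omega_j\phi_{m_j}$ be a successful output, and let $f=\ln(p/q_t)$.

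\paragraph{Step 2: the two posteriors nearly agree at some point.}
Let $\mathcal V$ be the set of nonnegative integer vectors $v$ with $\|v\|_1\le2^{11}$ that are supported on the variables of a single constraint. Then $|\mathcal V|=O(d)$. We claim that some $x$ satisfies
\begin{equation}\label{eq:goodx}
|f(x+v)-f(x)|=O(d\sqrt\eps)\qquad\text{for all }v\in\mathcal V .
\end{equation}
For $\|u\|\le2^{11}$, convexity gives $\int\phi_u^2/q_t\le\max_ie^{\|u-\mu_i\|^2}=O(1)$. If the score error is at most $\eps$, then by Cauchy--Schwarz
\[
\E_{x\sim\phi}|f(x+v)-f(x)|\le\|v\|\int_0^1\E_{y\sim\phi_{sv}}\|\nabla f(y)\|\,ds=O(\sqrt\eps).
\]
Summing over $\mathcal V$ proves the claim in this case. If instead $\TV(p,q_t)\le\eps$, the event $|p/q_t-1|>\sqrt\eps$ has probability at most $2\sqrt\eps$ under $q_t$. By Cauchy--Schwarz it has probability $O(\eps^{1/4})$ under each $\phi_v$. A union bound over $\mathcal V$, which contains $0$, proves the claim.

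Fix such an $x$. Let $\E_p$ denote expectation over a center $m$ of $p$ drawn from its posterior given $x$, and define $\E_q$ in the same way for $q_t$. We have
\[
\frac{p(x+v)}{p(x)}=\frac{\phi(x+v)}{\phi(x)}\,\E_p\,e^{\ip vm},
\]
and likewise for $q_t$. Since $\E_q\,e^{\ip vm}=O(1)$, Eq.~\eqref{eq:goodx} gives
\begin{equation}\label{eq:laplace}
\big|\E_p\,e^{\ip vm}-\E_q\,e^{\ip vm}\big|=\big|e^{f(x+v)-f(x)}-1\big|\;\E_q\,e^{\ip vm}=O(d\sqrt\eps)\qquad\text{for all }v\in\mathcal V .
\end{equation}

\paragraph{Step 3: rounding a center.}
Let $\rho=e^{-t}/K$, so that the centers of $q_t$ are the points $\rho z$. For a constraint on a set $S$ of variables, with satisfying assignments $\mathrm{Sat}\subseteq\{0,1\}^S$, define
\[
V_S(m)=\prod_{y\in\mathrm{Sat}}\ \sum_{j\in S}\big(e^{m(j)}-e^{\rho y(j)}\big)^2\ \ge0 ,
\]
where $m(j)$ is the $j$th coordinate of $m$. Let $V$ be the sum of these functions over all constraints. Since $|\mathrm{Sat}|\le2^{10}$, the function $V$ is a linear combination of the functions $e^{\ip vm}$ with $v\in\mathcal V$, and its coefficients have total absolute value $O(d)$. It vanishes at every center of $q_t$. So~\eqref{eq:laplace} yields
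\[
\E_pV=O(d^2\sqrt\eps)=O(K^{-2499}).
\]

Round a point $m$ to $\{0,1\}^d$ by comparing each coordinate with $\rho/2$. If the result violates a constraint, then every factor of the corresponding $V_S(m)$ is at least $(\rho/2)^2$, so $V(m)\ge(\rho/2)^{2048}$. For large $K$ this exceeds $\E_pV$. As $V\ge0$ and the weights of $p$ are positive, some center of $p$ rounds to a solution of $\Phi'$.

The reduction runs Step 1 with a polynomial time limit, rounds every center of the output, and accepts if one of them solves $\Phi'$. By part (a) of Lemma~\ref{lem:encode}, it never accepts an unsatisfiable $\Phi$. It accepts a large satisfiable $\Phi$ with probability at least $1/2$. Hence $\mathsf{NP}=\mathsf{RP}$.\qed

\end{document}
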